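\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\dd}{\mathrm{d}}

\title[$p$-adic $L$-values along blocks of weights]{Linear independence of $p$-adic $L$-values along blocks of weights}
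\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be a Dirichlet character and $K$ a number field. We bound from below the dimension of the $K$-vector space spanned by the values $L_p(i,\chi\omega^{1-i})$, where the weight $i$ runs through a union of blocks of consecutive integers, placed arbitrarily in $\{2,\dots,s\}$. For sets of positive density, blocks whose length is a large multiple of $s^{1/3}$ already give dimension at least $s^{1/3-\epsilon}$. We also prove that at least a constant times $s^{2/3}$ of the values of weight at most $s$ lie outside any given $K$-vector space of dimension at most $s^{2/3-\epsilon}$. For the full set of weights, Sprang's lower bound of order $\log s$ for the dimension becomes $(s/\log s)^{2/3}$. The same results hold for the $p$-adic Hurwitz zeta function.
\end{abstract}

\maketitle

\section{Introduction}

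Ap\'ery's theorem on $\zeta(3)$ \cite{apery} and the irrationality proof for $\zeta(5)$ recently posted by Fauzan \cite{fauzan} deal with single numbers. For large weights, our knowledge of odd zeta values concerns many of them at once. Rivoal and Ball--Rivoal \cite{rivoal,ball_rivoal} showed that the dimension of the span of the odd zeta values up to $\zeta(s)$ grows at least like $\log s$. This order of magnitude was first improved some twenty years later.

\begin{thm*}[Fischler, \cite{fischler}]
For all sufficiently large odd integers $s$,
\[
\dim_\QQ\bigl(\QQ+\zeta(3)\QQ+\zeta(5)\QQ+\dots+\zeta(s)\QQ\bigr)\geq 0.21\sqrt{\frac{s}{\log s}}.
\]
\end{thm*}

Mistiaen \cite{mistiaen} has extended this to Dirichlet $L$-values. For the number of irrational values, the elimination technique of \cite{zudilin,FSZ,lai_yu}, combined with Hankel determinants, gives slightly more.

\begin{thm*}[Fischler--Lai--Sprang--Zudilin, \cite{FLSZ}]
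For all sufficiently large odd integers $s$, at least $2.78\sqrt{s\log\log s/\log s}$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ are irrational.
\end{thm*}

We now fix a prime $p$. Calegari \cite{calegari} proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational, and the same is known for $\zeta_2(5)$ \cite{CDT,LSZ}. Results on $p$-adic Hurwitz zeta values at arguments of large $p$-adic norm can be found in \cite{beukers,bel,KP}. In what follows, all number fields are subfields of $\Cp$, Dirichlet characters are primitive with values in $\Cp$, and $\omega$ is the Teichm\"uller character. We write $L_p$ for the Kubota--Leopoldt $L$-function and $\zeta_p(i):=L_p(i,\omega^{1-i})$. Our starting point is the $p$-adic counterpart of the Ball--Rivoal theorem.

\begin{thm*}[Sprang, \cite{sprang}]
Let $\chi$ be a Dirichlet character, $K$ a number field and $\epsilon>0$. For all sufficiently large $s$,
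\[
\dim_K\Bigl(K+\sum_{i=2}^sL_p(i,\chi\omega^{1-i})K\Bigr)\geq\frac{(1-\epsilon)\log s}{2[K:\QQ](1+\log2)}.
\]
\end{thm*}

For $\chi=1$ and $K=\QQ$, Lai \cite{lai} has raised the right-hand side to $1.119\log s/(1+\log 2)$. A power of $s$ is known for the weaker question of irrationality.

\begin{thm*}[Lai--Sprang, \cite{lai_sprang}]
There is a constant $c_p>0$ such that, for all sufficiently large odd $s$, at least $c_p\sqrt{s/\log s}$ of the numbers $\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)$ are irrational.
\end{thm*}

Asai \cite[\S1]{asai} reports that Davidson has very recently announced the algebraic independence of the $p$-adic odd zeta values, and treats the argument as not yet confirmed. We have not seen that work and do not use it. If confirmed, it would supersede our results in the case $\chi=1$.

We strengthen Sprang's theorem in three ways. The bound becomes a power of $s$, the weights may be restricted to a subset of $\{2,\dots,s\}$, and some of the values may be discarded. By an \emph{$h$-block} we mean a set of $h$ consecutive integers, where $h\geq1$. A set is called \emph{$h$-thick} if it is a non-empty union of $h$-blocks. Our main theorem reads as follows.

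\begin{thm}\label{thm_main}
For every Dirichlet character $\chi$ there is an explicit constant $\kappa=\kappa(p,\chi)\in(0,1]$ with the following property. Let $K$ be a number field and let $I\subseteq\{2,\dots,s\}$ be $h$-thick. Let $Y\subseteq\Cp$ be a $K$-vector space of finite dimension $d$ containing $1$, and let $N$ be the number of $i\in I$ with $L_p(i,\chi\omega^{1-i})\notin Y$. For a positive integer $C$, put
\[
X:=\kappa\,\frac{|I|\log(1+C)}{[K:\QQ]\log s}.
\]
If $h^3X\geq s^2$, then
\[
N+Cd\geq\min\left\{\frac{hX}{s},\left(\frac{hX^2}{s}\right)^{1/3}\right\}.
\]
\end{thm}

The case $N=0$, $C=1$ gives lower bounds for
\[
d(I):=\dim_K\Bigl(K+\sum_{i\in I}L_p(i,\chi\omega^{1-i})K\Bigr).
\]

\begin{cor}\label{cor_dim}
Put $\lambda:=[K:\QQ]\log s$. The following estimates hold with implied constants depending only on $p$ and $\chi$.
\begin{enumerate}
\item If $I\subseteq\{2,\dots,s\}$ is $h$-thick, $|I|\geq\alpha s$ and $\kappa\alpha h^3\geq2s\lambda$, then
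\[
d(I)\gg\min\left\{\frac{\alpha h}{\lambda},\left(\frac{\alpha^2hs}{\lambda^2}\right)^{1/3}\right\}.
\]
\item If $I\subseteq\{2,\dots,s\}$ is a single $h$-block, then
\[
d(I)\gg\min\left\{\frac{h^2}{s\lambda},\frac{h}{(s\lambda^2)^{1/3}}\right\}.
\]
\item We have $d(\{2,\dots,s\})\gg(s/\lambda)^{2/3}$.
\end{enumerate}
\end{cor}

Taking for $C$ a small power of $s$ removes the logarithm.

\begin{cor}\label{cor_count}
Let $\epsilon>0$ and let $s$ be sufficiently large in terms of $p$, $\chi$, $[K:\QQ]$ and $\epsilon$. For every $K$-vector space $Y\subseteq\Cp$ of dimension at most $s^{2/3-\epsilon}$, at least
\[
\frac12\left(\frac{\kappa\epsilon s}{[K:\QQ]}\right)^{2/3}
\]
of the values $L_p(i,\chi\omega^{1-i})$, $2\leq i\leq s$, lie outside $Y$. In particular, the number of irrational values among $\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)$ is $\gg_p s^{2/3}$.
\end{cor}

\begin{cor}\label{cor_short}
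Let $\epsilon>0$ and let $Y\subseteq\Cp$ be a $K$-vector space containing $1$ with $h^2\dim_KY\leq s^{1-\epsilon}$. The $h$-blocks in $\{2,\dots,s\}$ on which all values $L_p(i,\chi\omega^{1-i})$ belong to $Y$ cover fewer than
\[
\frac{2[K:\QQ]}{\kappa\epsilon}\cdot\frac{s^2}{h^3}
\]
integers.
\end{cor}

Thus, as soon as $h/s^{1/3}\to\infty$, almost every $h$-block in $\{2,\dots,s\}$ carries a value outside $K$. The proof applies equally to the $p$-adic Hurwitz zeta function. Put $q_p:=p$ for $p\neq2$ and $q_2:=4$.

\begin{thm}\label{thm_Hurwitz}
Let $x\in\QQ$ with $|x|_p\geq q_p$. Theorem~\ref{thm_main} and its three corollaries hold with $\zeta_p(i,x)$ in place of $L_p(i,\chi\omega^{1-i})$, the constants now depending on $x$ instead of $\chi$.
\end{thm}

One expects that $1$ and all the $L$-values which do not vanish for parity reasons are linearly independent, so that $d(\{2,\dots,s\})=s/2+O(1)$. We fall short of this, and we do not reach a positive proportion either; see Remark~\ref{rem_limit}.

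Let us describe the strategy. As in \cite{sprang}, Volkenborn integration provides $p$-adic analytic functions whose Taylor coefficients at integers are linear forms in $L$-values. We multiply these functions by unknown polynomials and study the resulting Taylor coefficients at $0,1,\dots,n-1$ through an interpolation determinant in the sense of Laurent \cite{laurent}. No linear independence criterion is needed. The unknown polynomials are subject to auxiliary conditions, which cancel the poles responsible for large denominators and remove the irrational parts of the coefficients. Each condition makes the height of the determinant larger, while each analytic function makes the determinant $p$-adically smaller. Three operations shift this balance in our favour. The dilations $t\mapsto bt$ supply more unknowns, so that polynomials of low degree suffice. Lowering all weights by an integer $a$ gives new functions without new pole conditions, which allows the blocks to be short. Passing to progressions modulo $c$ gives new functions without new conditions for the poles or the discarded values, which produces the factor $\log(1+C)$.

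Several ingredients come from earlier work. Linear forms whose coefficients are related by dilations go back to Zudilin \cite{zudilin} and to \cite{FSZ,sprang,lai_yu}. Denominators of size $e^{O(n\log s)}$ instead of $e^{sn}$ were brought into this subject by Fischler \cite{fischler}. Hankel determinants are applied to zeta values in \cite{fauzan,FLSZ}. Our non-vanishing argument is a version of Shidlovsky's lemma for difference equations. Like the one in \cite[\S5]{FLSZ}, it rests on a difference equation having no rational solution.

Section~\ref{sec_volk} introduces the analytic functions and Section~\ref{sec_forms} the linear forms. Their coefficients are estimated in Section~\ref{sec_arith}, and the $p$-adic size of the determinant in Section~\ref{sec_padic}. The results above are deduced in Sections~\ref{sec_main} and~\ref{sec_hurwitz}. The proof of the non-vanishing result is postponed to Section~\ref{sec_zero}.

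\section{Volkenborn integration and periodic zeta functions}\label{sec_volk}

The Volkenborn integral is defined by $\int_{\Zp}f(y)\,\dd y:=\lim_{r\to\infty}p^{-r}\sum_{0\leq y<p^r}f(y)$. We only need it for power series $f=\sum_kc_ky^k$ over $\Cp$ with $c_k\to0$. For these it equals $\sum_kc_kB_k$, where the Bernoulli numbers satisfy $|B_k|_p\leq p$, and we have
\begin{equation}\label{eq_volk}
\Bigl|\int_{\Zp}f(y)\,\dd y\Bigr|_p\leq p\max_k|c_k|_p,\qquad\int_{\Zp}\bigl(f(y+1)-f(y)\bigr)\,\dd y=f'(0);
\end{equation}
see \cite[\S55]{schikhof}.

\begin{notation}\label{not_phi}
Let $K$ be a number field and $D$ a positive multiple of $q_p$. Let $\phi\colon\ZZ\to\Ocal_K$ be a $D$-periodic function which vanishes on $p\ZZ$ but not identically. For $i\geq2$ and $x\in\Cp$ with $|x|_p<1$, we define
\[
Z_i(x):=\frac1{(i-1)D}\sum_{m=1}^D\phi(m)\int_{\Zp}(x+m+Dy)^{1-i}\,\dd y,\qquad\theta_i:=Z_i(0).
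\]
Here and below, terms with $\phi(m)=0$ are omitted.
\end{notation}

The function $Z_i(x)$ is the $p$-adic substitute for $\sum_{m\geq1}\phi(m)(x+m)^{-i}$.

\begin{lem}\label{lem_Z}
Let $i\geq2$ and $|x|_p<1$.
\begin{enumerate}
\item We have $Z_i(x)=\sum_{\tau\geq0}\binom{-i}{\tau}\theta_{i+\tau}x^\tau$, and the coefficients of this series are $p$-adically bounded.
\item For every integer $u\geq0$, we have $Z_i(x+uD)=Z_i(x)-\sum_{m=1}^{uD}\phi(m)(x+m)^{-i}$.
\end{enumerate}
\end{lem}

\begin{proof}
$(a)$ For $p\nmid m$, every power of $m+Dy$ is a power series in $y$ with coefficients in $\Zp$ tending to $0$. By \eqref{eq_volk}, we may integrate the expansion
\[
(x+m+Dy)^{1-i}=\sum_{\tau\geq0}\binom{1-i}{\tau}(m+Dy)^{1-i-\tau}x^\tau
\]
term by term, and the resulting coefficients are bounded. It remains to note that $\frac{i+\tau-1}{i-1}\binom{1-i}{\tau}=\binom{-i}{\tau}$.

$(b)$ The case $u=1$ is the second formula in \eqref{eq_volk}. The general case follows by induction, since $\phi$ is periodic.
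\end{proof}

Extend $\omega$ multiplicatively to $\Qp^\times$ by $\omega(p):=p$, and put $\langle x\rangle:=x/\omega(x)$. We recall two formulas from \cite[\S\S11.2, 11.3]{cohen}; see also \cite[\S3]{sprang}. For $i\geq2$ and $x\in\Qp$ with $|x|_p\geq q_p$,
\begin{equation}\label{eq_hurwitz}
\omega(x)^{1-i}\zeta_p(i,x)=\frac1{i-1}\int_{\Zp}(x+y)^{1-i}\,\dd y.
\end{equation}
If the conductor of a character $\psi$ divides $D$, then
\[
L_p(i,\psi)=\frac{\langle D\rangle^{1-i}}{D}\sum_{\substack{1\leq m\leq D\\ p\nmid m}}\psi(m)\,\zeta_p\Bigl(i,\frac mD\Bigr).
\]
Suppose that the conductor of $\chi$ divides $D$ and that $\phi(m)=\chi(m)$ for $p\nmid m$. Taking $\psi=\chi\omega^{1-i}$ and inserting \eqref{eq_hurwitz}, we obtain
\begin{equation}\label{eq_theta_L}
\theta_i=L_p(i,\chi\omega^{1-i}).
\end{equation}

\section{\texorpdfstring{Linear forms in $p$-adic $L$-values with related coefficients}{Linear forms in p-adic L-values with related coefficients}}\label{sec_forms}

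We keep Notation~\ref{not_phi} and fix the following data.

\begin{notation}\label{not_main}
Let $I\subseteq\{2,\dots,s\}$, and let $Y\subseteq\Cp$ be a $K$-vector space with basis $\xi_0=1,\xi_1,\dots,\xi_{d-1}$. Put $E:=\{i\in I:\theta_i\notin Y\}$ and $N:=|E|$, and write
\[
\theta_i=\sum_{l=0}^{d-1}\gamma_{i,l}\xi_l,\qquad\gamma_{i,l}\in K,\quad i\in I\setminus E.
\]
Let $A,B,C,T$ be positive integers and let $I'$ be a non-empty set of integers such that
\begin{equation}\label{eq_Iprime}
k-a+\tau\in I\quad\text{for all }k\in I',\ 0\leq a<A,\ 0\leq\tau<T.
\end{equation}
In particular, $I'\subseteq I$ and $T\leq s$. Finally, set $M:=C!$ and
\begin{align*}
\Fcal&:=\{(a,c,r)\in\ZZ^3:0\leq a<A,\ 1\leq c\leq C,\ 0\leq r<c\},\\
R&:=sDB^2+AT(N+Cd).
\end{align*}
The letter $n$ denotes a multiple of $M$ with $n\geq2M$. It will tend to infinity while all other data stay fixed. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this limit and may depend on these data.
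\end{notation}

Let $\Mcal$ be the free $K[t]$-module, of rank $g:=B|I'|+|\Fcal|$, consisting of the tuples
\[
(P,Q)=\bigl((P_{b,k})_{1\leq b\leq B,\,k\in I'},(Q_\nu)_{\nu\in\Fcal}\bigr)
\]
of polynomials in $K[t]$. The \emph{degree} of a tuple is the largest degree of its components. To a tuple and an index $\nu=(a,c,r)\in\Fcal$ we attach the function
\begin{equation}\label{eq_F}
F_\nu(t):=Q_\nu(t)+\sum_{b,k}P_{b,k}(t)f_{\nu,b,k}(t),
\end{equation}
where
\[
f_{\nu,b,k}(t):=\Bigl(\frac{Db}{c}\Bigr)^{k-a}Z_{k-a}\Bigl(\frac{Db(t-r)}{c}\Bigr).
\]
These functions are analytic on the disc $|t-r|_p<|c/D|_p$, which contains $r+c\ZZ$. On this disc, Lemma~\ref{lem_Z}(b) gives
\begin{equation}\label{eq_f_shift}
f_{\nu,b,k}(t+uc)=f_{\nu,b,k}(t)-\sum_{m=1}^{Dbu}\phi(m)\Bigl(t-r+\frac{cm}{Db}\Bigr)^{a-k},\qquad u\in\ZZ_{\geq0}.
\end{equation}

For $0\leq a<A$, $1\leq c\leq C$ and an integer $0\leq j<n$, let $\nu(a,c,j)$ be the triple $(a,c,r)\in\Fcal$ with $r\equiv j\bmod c$. To expand $F_{\nu(a,c,j)}$ at $t=j$, we define for $\alpha\in\QQ$ and $i\in I$
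\begin{align*}
S_{a,b,\alpha}(t)&:=\sum_{k\in I'}P_{b,k}(t)(t-\alpha)^{a-k}=(t-\alpha)^aS_{0,b,\alpha}(t),\\
\rho_{i,a,j}(z)&:=\sum_{b=1}^B(Db)^i\sum_{\substack{k\in I'\\k\leq i+a}}\binom{a-k}{i+a-k}z^{i+a-k}P_{b,k}(j+z).
\end{align*}
Let $\nu=\nu(a,c,j)=(a,c,r)$. We apply \eqref{eq_f_shift} with $t=r+z$ and $uc=j-r$, and expand $f_{\nu,b,k}(r+z)$ by Lemma~\ref{lem_Z}(a). By \eqref{eq_Iprime}, only weights in $I$ occur modulo $z^T$, and we get
\begin{multline}\label{eq_expansion}
F_\nu(j+z)\equiv Q_\nu(j+z)-\sum_{b=1}^B\sum_{m=1}^{Db(j-r)/c}\phi(m)\,S_{a,b,j-cm/(Db)}(j+z)\\
+\sum_{i\in I}c^{-i}\rho_{i,a,j}(z)\,\theta_i\pmod{z^T}.
\end{multline}
The points $\alpha=j-cm/(Db)$ in this formula lie in $\frac1{Db}\ZZ\cap[0,j)$. It will be important that $\rho_{i,a,j}$ does not depend on $c$. Writing $S^+$ for the polynomial part of a rational function $S$, we put
\[
\rho_{0,a,c,j}(z):=Q_\nu(j+z)-\sum_{b=1}^B\sum_{m=1}^{Db(j-r)/c}\phi(m)\,S^+_{a,b,j-cm/(Db)}(j+z).
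\]

\begin{defin}\label{def_forms}
Let $a,b,c,j$ run through the ranges above, and let $0\leq\tau<T$. The \emph{auxiliary forms} are the following $K$-linear maps $\Mcal\to K$:
\begin{enumerate}[label=(A\arabic*)]
\item the coefficient of $(t-\alpha)^{-e}$ in the polar part of $S_{0,b,\alpha}$, for $1\leq e\leq s$ and $\alpha\in\frac1{Db}\ZZ\cap[0,n)$;
\item the coefficient of $z^\tau$ in $\rho_{i,a,j}$, for $i\in E$;
\item the coefficient of $z^\tau$ in $\sum_{i\in I\setminus E}\gamma_{i,l}c^{-i}\rho_{i,a,j}$, for $1\leq l<d$.
\end{enumerate}
The \emph{main form} $\Lambda_{a,c,j,\tau}\colon\Mcal\to K$ is the coefficient of $z^\tau$ in
\[
\rho_{0,a,c,j}+\sum_{i\in I\setminus E}\gamma_{i,0}c^{-i}\rho_{i,a,j}.
\]
A tuple is \emph{admissible} if all auxiliary forms vanish on it.
\end{defin}

There are at most $sDB^2n$ forms of type (A1), $NATn$ of type (A2) and $(d-1)ACTn$ of type (A3). Together with the $ACTn$ main forms, this makes at most $Rn$ forms.

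\begin{prop}\label{prop_taylor}
Regard the coefficient of $z^\tau$ in $F_{\nu(a,c,j)}(j+z)$ as a linear map $\Mcal\to\Cp$. It differs from $\Lambda_{a,c,j,\tau}$ by a $\Cp$-linear combination of auxiliary forms.
\end{prop}

\begin{proof}
Every coefficient of the polar part $S_{a,b,\alpha}-S^+_{a,b,\alpha}$ is a coefficient of the polar part of $S_{0,b,\alpha}$. Since $\alpha\neq j$ in \eqref{eq_expansion}, replacing $S$ by $S^+$ changes the coefficient of $z^\tau$ by a combination of forms of type (A1). The rest of the difference consists of forms of type (A2) multiplied by $c^{-i}\theta_i$, and forms of type (A3) multiplied by $\xi_l$.
\end{proof}

We shall work in the space $\Mcal_\delta$ of tuples of degree at most
\begin{equation}\label{eq_delta}
\delta:=\Bigl\lfloor\frac{Rn}{B|I'|}\Bigr\rfloor+gsDM\cdot B!=\frac{Rn}{B|I'|}+O(1).
\end{equation}
Since $|I'|\leq s$, we have $\delta\geq DBn$. The following non-vanishing result is proved in Section~\ref{sec_zero}.

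\begin{prop}\label{prop_zero}
The $ACTn$ main forms are linearly independent on the space of admissible tuples in $\Mcal_\delta$.
\end{prop}

As a basis of $\Mcal_\delta$ we take the tuples with exactly one non-zero component, this component being
\[
P_{b,k}=\binom{Dbt}{l}\qquad\text{or}\qquad Q_\nu=\binom{Dt}{l},\qquad0\leq l\leq\delta.
\]
By the \emph{coefficients} of a form we mean its values on this basis. Select a maximal set of auxiliary forms which is linearly independent on $\Mcal_\delta$, and add all main forms. By Proposition~\ref{prop_zero}, the resulting forms are linearly independent on $\Mcal_\delta$. Their coefficient matrix therefore has an invertible square submatrix $\Xi_n$ with one row for each selected form. The size of $\Xi_n$ is at most $Rn$.

\section{Arithmetic properties and growth of the coefficients}\label{sec_arith}

Put $\ell_\delta:=\lcm(1,\dots,\delta)$ and $\Delta:=\gcd(\delta!,\ell_\delta^{\,s})$.

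\begin{lem}\label{lem_binom}
Let $l,x_0,x_1\in\{0,\dots,\delta\}$, and let $e,\tau\geq0$ be integers with $e+\tau\leq s$. Let $\beta$ be the coefficient of $(x-x_1)^\tau$ in the polynomial part of $\binom xl(x-x_0)^{-e}$. Then
\[
\Delta\beta\in\ZZ\qquad\text{and}\qquad|\beta|\leq(\delta+1)4^\delta.
\]
\end{lem}

\begin{proof}
For $y\in\ZZ$, define $(\nabla_yf)(x):=(f(x)-f(y))/(x-y)$. With $f=\binom xl$, we have $\beta=(\nabla_{x_1}^\tau\nabla_{x_0}^ef)(x_1)$. The operator $\nabla_y$ preserves $\ZZ[x]$, so $\delta!\,\beta\in\ZZ$. The polynomials $\binom{x-y}{k}$, $0\leq k\leq\delta$, form a $\ZZ$-basis of the integer-valued polynomials of degree at most $\delta$, and
\[
\nabla_y\binom{x-y}{k}=\frac1k\binom{x-y-1}{k-1}\qquad\text{for }k\geq1.
\]
Hence $\ell_\delta\nabla_y$ preserves these integer-valued polynomials, and $\ell_\delta^{\,s}\beta\in\ZZ$. This proves the first claim. For the second, we use
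\[
\beta=\frac1{2\pi\sqrt{-1}}\oint_{|x|=\delta+1}\binom xl\frac{\dd x}{(x-x_0)^e(x-x_1)^{\tau+1}}.
\]
On the contour we have $|x-x_0|\geq1$, $|x-x_1|\geq1$ and $\bigl|\binom xl\bigr|\leq\binom{\delta+l}{l}\leq4^\delta$.
\end{proof}

\begin{lem}\label{lem_Delta}
We have $\log\Delta\leq\delta(\log s+1)+o(n)$.
\end{lem}

\begin{proof}
For a prime $q\leq\delta/s$, the $q$-part of $\ell_\delta^{\,s}$ is at most $\delta^s$. For the other primes, we use that the $q$-part of $\delta!$ is at most $q^{\delta/(q-1)}$. This gives
\[
\log\Delta\leq s\,\pi(\delta/s)\log\delta+\delta\sum_{\delta/s<q\leq\delta}\frac{\log q}{q-1}.
\]
By the prime number theorem, the two terms are $\delta+o(\delta)$ and $\delta\log s+o(\delta)$.
\end{proof}

Fix a positive integer $c_0$ such that all the numbers $c_0\gamma_{i,l}c^{-i}$ lie in $\Ocal_K$, and set
\[
\Theta_n:=\det(c_0\Delta\,\Xi_n)\neq0.
\]

\begin{prop}\label{prop_height}
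The matrix $c_0\Delta\,\Xi_n$ has entries in $\Ocal_K$, and
\[
\log|\Theta_n|_p\geq-[K:\QQ]\,Rn\delta\,(\log s+1+\log4)+o(n^2).
\]
\end{prop}

\begin{proof}
Substitute $x=Dbt$ or $x=Dt$, according to the basis element. The points $\alpha$ and $j$ then become integers between $0$ and $DBn\leq\delta$. Each entry of $c_0\Xi_n$ is thus a sum of $O(n)$ numbers $\beta$ as in Lemma~\ref{lem_binom}, each multiplied by an element of a finite subset of $\Ocal_K$ independent of $n$. Indeed, for the terms coming from $S^+$ we have $e+\tau=k-a+\tau\leq s$ by \eqref{eq_Iprime}, and all other terms are Taylor coefficients of order less than $s$, with $e=0$.

By Lemmas~\ref{lem_binom} and~\ref{lem_Delta}, the entries of $c_0\Delta\,\Xi_n$ lie in $\Ocal_K$, and under every complex embedding of $K$ their absolute values are at most $\exp(\delta(\log s+1+\log4)+o(n))$. Expanding the determinant yields
\[
\log|N_{K/\QQ}(\Theta_n)|\leq[K:\QQ]\,Rn\delta\,(\log s+1+\log4)+o(n^2).
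\]
Finally, $|\Theta_n|_p\geq|N_{K/\QQ}(\Theta_n)|_p\geq|N_{K/\QQ}(\Theta_n)|^{-1}$, because $\Theta_n$ is a non-zero element of $\Ocal_K$.
\end{proof}

\section{\texorpdfstring{The $p$-adic size of the determinant}{The p-adic size of the determinant}}\label{sec_padic}

We now use that the functions $F_\nu$ converge on discs strictly larger than those spanned by the interpolation points.

\begin{prop}\label{prop_padic}
We have
\[
\log|\Theta_n|_p\leq-\frac12AT^2n^2\log p\sum_{c=1}^C\frac1c+Rn\delta\log2+O(n).
\]
\end{prop}

\begin{proof}
Let $\nu=(a,c,r)$. For a basis element of $\Mcal_\delta$, the function $F_\nu(r+cw)$ is either zero or one of
\[
\binom{D(r+cw)}{l},\qquad\binom{Db(r+cw)}{l}\Bigl(\frac{Db}c\Bigr)^{k-a}Z_{k-a}(Dbw).
\]
After multiplication by $l!$, both binomial coefficients lie in $\ZZ[Dw]$. Moreover, $|l!|_p^{-1}\leq p^{\delta/(p-1)}\leq2^\delta$ and $p\mid D$. By Lemma~\ref{lem_Z}(a), the coefficient of $w^m$ in $F_\nu(r+cw)$ therefore has $p$-adic norm at most $c_12^\delta p^{-m}$, with $c_1$ independent of $m$ and $n$. Let $V_{\nu,m}$ be the row vector of these coefficients, indexed by the columns of $\Xi_n$.

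On $\Mcal_\delta$, every auxiliary form is a linear combination of the selected ones. By Proposition~\ref{prop_taylor}, we do not change $\det\Xi_n$ if we replace the row of $\Lambda_{a,c,j,\tau}$ by the row of Taylor coefficients
\[
c^{-\tau}\sum_{m\geq\tau}\binom m\tau\Bigl(\frac{j-r}c\Bigr)^{m-\tau}V_{\nu,m},\qquad\nu=\nu(a,c,j)=(a,c,r).
\]
We do this for all main forms and expand the determinant by multilinearity in these rows. Each index $\nu=(a,c,r)$ occurs in exactly $u_\nu:=Tn/c$ rows. In a non-zero term of the expansion, these rows use pairwise distinct values of $m$, whose sum is at least $u_\nu(u_\nu-1)/2$.

The auxiliary rows of $c_0\Delta\,\Xi_n$ are integral, $c_0\Delta$ and $(j-r)/c$ are integers, and the factors $c^{-\tau}$ are bounded independently of $n$. Hence
\[
\log|\Theta_n|_p\leq\sum_{\nu\in\Fcal}\Bigl(u_\nu\delta\log2-\frac12u_\nu^2\log p\Bigr)+O(n).
\]
The claim follows from $\sum_\nu u_\nu=ACTn\leq Rn$ and $\sum_\nu u_\nu^2=AT^2n^2\sum_{c\leq C}1/c$.
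\end{proof}

\begin{cor}\label{cor_key}
In the situation of Notation~\ref{not_main},
\[
\bigl(sDB^2+AT(N+Cd)\bigr)^2\geq\frac{AT^2B\,|I'|\log(1+C)}{21\,[K:\QQ]\log s}.
\]
\end{cor}

\begin{proof}
Compare Propositions~\ref{prop_height} and~\ref{prop_padic}, insert \eqref{eq_delta}, divide by $n^2$ and let $n\to\infty$. Since $1+\log8<4$, we obtain
\[
\frac12AT^2\log(1+C)\log p\leq[K:\QQ]\frac{R^2}{B|I'|}(\log s+4).
\]
Now use $\log s+4\leq7\log s$ and $\log p>2/3$.
\end{proof}

\section{Proof of the main result}\label{sec_main}

It remains to choose the parameters. We do this for an arbitrary $\phi$.

\begin{prop}\label{prop_general}
In the situation of Notation~\ref{not_phi}, the assertion of Theorem~\ref{thm_main} holds for the field $K$, with $\theta_i$ in place of $L_p(i,\chi\omega^{1-i})$ and with $\kappa=10^{-5}D^{-2}$.
\end{prop}

\begin{proof}
Put $T:=\lceil h/4\rceil$ and let $1\leq A\leq T$. Let $I'$ be the set of all $k$ with $\{k-A+1,\dots,k+T-1\}\subseteq I$, so that \eqref{eq_Iprime} holds. Every maximal block of $I$ has at least $h$ elements, of which $A+T-2<h/2$ are missing from $I'$. Thus $|I'|\geq|I|/2$. As $10^5/42>16^2$, Corollary~\ref{cor_key} gives
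\[
sDB^2+AT(N+Cd)\geq16DT\sqrt{ABX}.
\]
Suppose that
\begin{equation}\label{eq_choice}
s^2B^3\leq4Ah^2X.
\end{equation}
Then $sB^2\leq2h\sqrt{ABX}\leq8T\sqrt{ABX}$, and consequently
\begin{equation}\label{eq_final}
N+Cd\geq8\sqrt{BX/A}.
\end{equation}

If $h^2X\geq s^2$, we take $A:=1$ and $B:=\lfloor(h^2X/s^2)^{1/3}\rfloor$. Then \eqref{eq_choice} holds and $B\geq\frac12(h^2X/s^2)^{1/3}$, so \eqref{eq_final} gives $N+Cd\geq(hX^2/s)^{1/3}$.

If $h^2X<s^2\leq h^3X$, we take $B:=1$ and $A:=\lceil s^2/(4h^2X)\rceil$. Then $A\leq T$, condition \eqref{eq_choice} holds, and $A\leq s^2/(h^2X)$. Now \eqref{eq_final} gives $N+Cd\geq hX/s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $D$ be the least common multiple of $q_p$ and the conductor of $\chi$. Put $\phi(m):=\chi(m)$ for $p\nmid m$, and $\phi(m):=0$ otherwise. Let $K'$ be generated over $K$ by the values of $\chi$, so that $[K':K]\leq D$. Replacing $(K,Y)$ by $(K',K'Y)$ increases neither $d$ nor $N$. By \eqref{eq_theta_L} and Proposition~\ref{prop_general} for $K'$, the theorem holds with $\kappa=10^{-5}D^{-3}$.
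\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dim}]
Let $Y$ be spanned by $1$ and the values with $i\in I$, and take $C=1$. Then $N=0$ and $X=\kappa|I|(\log2)/\lambda\leq|I|$. In $(a)$, the hypothesis ensures $h^3X\geq s^2$, and Theorem~\ref{thm_main} gives the claim. In $(b)$, the theorem gives the claim if $h^3X\geq s^2$. Otherwise $(hX/s)^2\leq h^3X/s^2<1$, and the claim follows from $d(I)\geq1$. Part $(c)$ follows from $(b)$ with $h=s-1$, again using $d(I)\geq1$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor_count} and~\ref{cor_short}]
In both cases we take $C:=\lfloor s^{\epsilon/2}\rfloor$, so that
\begin{equation}\label{eq_X}
X\geq\frac{\kappa\epsilon|I|}{2[K:\QQ]}.
\end{equation}
For Corollary~\ref{cor_count}, apply Theorem~\ref{thm_main} to $K+Y$, with $I=\{2,\dots,s\}$ and $h=s-1$. For large $s$ we have $h^2X\geq s^2$, the minimum is attained by the second term, and
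\[
N\geq\Bigl(1-\frac1s\Bigr)\left(\frac{\kappa\epsilon s}{2[K:\QQ]}\right)^{2/3}-s^{\epsilon/2}\bigl(s^{2/3-\epsilon}+1\bigr).
\]
We may assume $\epsilon\leq2/3$ here, so the subtracted term is $O(s^{2/3-\epsilon/2})$, and the claim follows from $2^{-2/3}>1/2$. Indeed, if $\epsilon>2/3$, then $Y=0$, and the claim only asks for $O(s^{2/3})$ non-zero values. A positive proportion of the values is non-zero, because on a suitable arithmetic progression they are interpolated by a non-zero $p$-adic meromorphic function, which has finitely many zeros in $\Zp$.

For Corollary~\ref{cor_short}, let $I$ be the union of the blocks in question, which we may assume to be non-empty. Then $N=0$ and $Cd<s/h^2$. If we had $h^3X\geq s^2$, Theorem~\ref{thm_main} would give $Cd\geq\min\{s/h^2,s/h^{5/3}\}=s/h^2$. Hence $X<s^2/h^3$, and \eqref{eq_X} yields the bound for $|I|$.
\end{proof}

\begin{rem}\label{rem_limit}
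No other choice of parameters improves the exponent $2/3$. If $d\geq s^{2/3}$, then
\[
R^2\geq(sB^2)^{1/2}(ATCd)^{3/2}\geq AT^2BsC,
\]
so the inequality of Corollary~\ref{cor_key} holds automatically.
\end{rem}

\section{\texorpdfstring{The proof for $p$-adic Hurwitz zeta values}{The proof for p-adic Hurwitz zeta values}}\label{sec_hurwitz}

We prove Theorem~\ref{thm_Hurwitz}. Let $D$ be the denominator of $x$, which is a multiple of $q_p$. Write $x=u+m_0/D$ with $u\in\ZZ$ and $0<m_0<D$. Then $p\nmid m_0$. Let $\phi$ be the characteristic function of $m_0+D\ZZ$. Formula \eqref{eq_hurwitz} and the second formula in \eqref{eq_volk} show that
\[
\omega(x)^{1-i}\zeta_p(i,x)\in D^i\theta_i+\QQ.
\]
The field $K':=K(\omega(x))$ has degree at most $p-1\leq D$ over $K$. If $\zeta_p(i,x)\in Y$, then $\theta_i\in K'Y$. Proposition~\ref{prop_general}, applied to $K'$ and $K'Y$, thus proves the analogue of Theorem~\ref{thm_main} with $\kappa=10^{-5}D^{-3}$. The three corollaries follow exactly as before.\qed

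\section{Proof of the non-vanishing result}\label{sec_zero}

In this section we prove Proposition~\ref{prop_zero}. Without a bound on the degree, the tuples $(0,Q)$ would already realize all values of the main forms. We shall lower their degree by subtracting tuples on which all forms vanish.

Let $\Zcal\subseteq\Mcal$ be the common kernel of all auxiliary and main forms. By Proposition~\ref{prop_taylor}, a tuple lies in $\Zcal$ if and only if it satisfies the following conditions, with the indices ranging as in Definition~\ref{def_forms}:
\begin{enumerate}[label=(Z\arabic*)]
\item for each $\alpha$, the functions $S_{0,b,\alpha}$ are polynomials;
\item for each $j$, the polynomials in (A2) and (A3) and the series $F_{\nu(a,c,j)}(j+z)$ vanish modulo $z^T$.
\end{enumerate}
In particular, $\Zcal$ is a $K[t]$-submodule of $\Mcal$. For $\nu=(a,c,r)$, put
\[
G_{\nu,b,k}(t):=\sum_{m=1}^{DbM/c}\phi(m)\Bigl(t-r+\frac{cm}{Db}\Bigr)^{a-k}.
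\]
By \eqref{eq_f_shift}, this equals $f_{\nu,b,k}(t)-f_{\nu,b,k}(t+M)$. We define a map $\sigma$ on $\Mcal\otimes_{K[t]}K(t)$, semilinear with respect to $t\mapsto t+M$, by
\[
\sigma(P,Q):=\Bigl(P(t+M),\Bigl(Q_\nu(t+M)-\sum_{b,k}P_{b,k}(t+M)G_{\nu,b,k}(t)\Bigr)_{\nu\in\Fcal}\Bigr).
\]
The functions attached to $\sigma(P,Q)$ by \eqref{eq_F} are the $F_\nu(t+M)$. Finally, let
\[
\Omega(t):=\prod_\alpha(t-\alpha)^s,\qquad\alpha\in\frac1{D\cdot B!}\ZZ\cap[n-M,n).
\]
Its degree $sDM\cdot B!$ is independent of $n$.

\begin{lem}\label{lem_shift}
If $W\in\Zcal$, then $\Omega\,\sigma(W)$ lies in $\Zcal$ and has degree at most $\deg W+\deg\Omega$.
\end{lem}

\begin{proof}
Let $W=(P,Q)$. The sum $\sum_kP_{b,k}(t+M)G_{\nu,b,k}(t)$ is a linear combination of functions $S_{a,b,\alpha}(t+M)$ with $\alpha\in\frac1{Db}\ZZ\cap[r,r+M)$. These $\alpha$ lie in $[0,n)$, so by (Z1) the sum is a polynomial of degree at most $\deg W$. Hence $\sigma(W)\in\Mcal$ and $\deg\sigma(W)\leq\deg W$.

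The conditions for $\sigma(W)$ at $\alpha$ and $j$ are the conditions for $W$ at $\alpha+M$ and $j+M$, as every $c$ divides $M$. They hold whenever $\alpha,j<n-M$. At the remaining points, the factor $\Omega$ vanishes to order $s$. This enforces (Z1) and (Z2), since $k\leq s$ and $T\leq s$.
\end{proof}

The tuples $(P,0)$ of degree at most $\lfloor Rn/(B|I'|)\rfloor$ form a $K$-vector space of dimension greater than $Rn$. Hence a non-zero one lies in $\Zcal$; call it $W$. Let $\Ncal$ be the $K(t)$-span of $W,\sigma(W),\sigma^2(W),\dots$, and let $\mu\leq g$ be its dimension. Then $\Ncal$ is stable under $\sigma$, and the tuples $(\Omega\sigma)^i(W)$, $0\leq i<\mu$, form a basis of $\Ncal$. By Lemma~\ref{lem_shift} and \eqref{eq_delta}, this basis is contained in $\Zcal\cap\Mcal_\delta$.

\begin{lem}\label{lem_division}
Every element of $\Ncal\cap\Mcal$ is congruent modulo $\Zcal$ to an element of $\Mcal_\delta$.
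\end{lem}

\begin{proof}
We view tuples as polynomials with coefficients in $K^g$. Among the bases of $\Ncal$ contained in $\Zcal\cap\Mcal_\delta$, choose one, say $W_1,\dots,W_\mu$, for which the sum of the degrees is minimal. The leading coefficients of the $W_i$ are linearly independent, for a relation would allow us to lower the degree of the $W_i$ of highest degree occurring in it.

Let $U\in\Ncal\cap\Mcal$ have degree greater than $\delta$. Its leading coefficient lies in the span of those of the $W_i$, since otherwise $U,W_1,\dots,W_\mu$ would be linearly independent over $K(t)$. Subtracting a $K$-linear combination of the tuples $t^{\deg U-\deg W_i}W_i\in\Ncal\cap\Zcal$ therefore lowers the degree of $U$. We conclude by induction.
\end{proof}

We shall use two elementary facts about the shift $t\mapsto t+M$. First, a subspace of $K(t)^e$ which is stable under the shift has a basis of constant vectors. Indeed, its reduced echelon basis is unique, hence invariant under the shift, and periodic rational functions are constant.

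Second, call a rational function \emph{summable} if it has the form $U(t+M)-U(t)$ with $U\in K(t)$. A summable function never has exactly one pole in a class modulo $M\ZZ$. Indeed, if $U$ has poles in the class, the first being $\alpha_1$ and the last $\alpha_2$, then $U(t+M)-U(t)$ has poles at both $\alpha_1-M$ and $\alpha_2$.

By the first fact, the elements of $\Ncal$ with $P=0$ are the tuples $(0,Q)$ with $Q\in\Ncal_0\otimes_KK(t)$, for a certain subspace $\Ncal_0\subseteq K^\Fcal$.

\begin{lem}\label{lem_surj}
For each $0\leq j<n$, the map
\[
\Ncal_0\longrightarrow K^{AC},\qquad v\longmapsto(v_{\nu(a,c,j)})_{a,c},
\]
is surjective.
\end{lem}

\begin{proof}
The image of $\Ncal$ under $(P,Q)\mapsto P$ is stable under the shift, and it is non-zero by the choice of $W$. So $\Ncal$ contains an element $(P,Q)$ in which $P=(P_{b,k})$ is a non-zero constant vector. The difference $(P,Q)-\sigma(P,Q)$ has vanishing first part, and therefore
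\[
\Bigl(Q_\nu(t)-Q_\nu(t+M)+\sum_{b,k}P_{b,k}G_{\nu,b,k}(t)\Bigr)_{\nu\in\Fcal}\in\Ncal_0\otimes_KK(t).
\]
Suppose that a non-zero vector $(w_{a,c})$ is orthogonal to the image of the map in the lemma. Then
\[
\sum_{a,c}w_{a,c}\sum_{b,k}P_{b,k}G_{\nu(a,c,j),b,k}(t)
\]
is summable.

For fixed $a,b,c,k$, consider the functions $\phi(m)(t-j+cm/(Db))^{a-k}$ with $m\in\ZZ$. Increasing $m$ by $DbM/c$ amounts to replacing $t$ by $t+M$. The function $G_{\nu(a,c,j),b,k}$ is their sum over $DbM/c$ consecutive values of $m$, because $Db(j-r)/c$ is a multiple of $D$. Up to a summable function, we may replace this range by $1\leq m\leq DbM/c$. It follows that
\[
G(t):=\sum_{a,c}w_{a,c}\sum_{b,k}P_{b,k}\sum_{m=1}^{DbM/c}\phi(m)\Bigl(t-j+\frac{cm}{Db}\Bigr)^{a-k}
\]
is summable. All poles of $G$ lie in $[j-M,j)$, so they are pairwise incongruent modulo $M$. By the second fact, $G$ has no poles.

Now let $c$ be minimal such that some $w_{a,c}$ is non-zero, let $b$ be maximal such that some $P_{b,k}$ is non-zero, and let $m\geq1$ be minimal with $\phi(m)\neq0$. Every other triple $(c',b',m')$ contributing to $G$ satisfies $c'm'/b'>cm/b$. With $y:=t-j+cm/(Db)$, the terms of $G$ which are singular at $y=0$ therefore add up to
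\[
\phi(m)\Bigl(\sum_aw_{a,c}y^a\Bigr)\Bigl(\sum_kP_{b,k}y^{-k}\Bigr).
\]
This is a non-zero Laurent polynomial, and it contains only negative powers of $y$ because $k-a\geq2$. So $G$ has a pole, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_zero}]
Let numbers $v_{a,c,j,\tau}\in K$ be given. By Lemma~\ref{lem_surj} and the Chinese remainder theorem, there is a $Q\in\Ncal_0\otimes_KK[t]$ such that
\[
Q_{\nu(a,c,j)}(j+z)\equiv\sum_{\tau=0}^{T-1}v_{a,c,j,\tau}z^\tau\pmod{z^T}\qquad\text{for all }a,c,j.
\]
The tuple $(0,Q)$ is admissible and lies in $\Ncal\cap\Mcal$, and $\Lambda_{a,c,j,\tau}(0,Q)=v_{a,c,j,\tau}$. By Lemma~\ref{lem_division}, some tuple in $\Mcal_\delta$ gives the same values to all auxiliary and main forms. Thus the main forms take arbitrary prescribed values on the admissible tuples in $\Mcal_\delta$, and so they are linearly independent there.
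\end{proof}

\end{document}
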